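\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand\F{\mathbb{F}}
\newcommand\Fbar{\overline{\mathbb{F}}_q}
\newcommand\Ql{\overline{\mathbb{Q}}_\ell}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Aff{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\M{\mathcal{M}}
\newcommand{\asum}{\sideset{}{^{\ast}}\sum}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hooley's conjecture over function fields]{Hooley's conjecture on the Pell equation over function fields}
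\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<\alpha<1$, and fix a finite field $\F_q$ of characteristic at least $5$ that is large enough in terms of $\alpha$. We prove an asymptotic formula, as $n\to\infty$, for the number of monic $D\in\F_q[T]$ of degree $2n$ for which the equation
$$t^2-Dw^2=1$$
has a fundamental solution of size at most $|D|^{1/2+\alpha}$. Over the integers, Hooley proved such a formula for $\alpha\le 1/2$ and conjectured one for larger $\alpha$. For $1/2<\alpha<1$ we find the analogue of his main term, together with a further term of the same order. The main input is square-root cancellation for the congruence $au^2\equiv c\pmod{v^2}$ with $a$ and $u$ of restricted degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hooley's conjecture and its function field analogue}

For a positive non-square integer $D$, let $\epsilon_D=t+w\sqrt D$ be the fundamental solution of the Pell equation
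\begin{equation}\label{pell}
t^2-Dw^2=1.
\end{equation}
One always has $\epsilon_D>\sqrt D$, and $\epsilon_D$ is expected to be far larger than this for most $D$. Let $S(x,\alpha)$ be the number of non-square $D\le x$ with $\epsilon_D\le D^{1/2+\alpha}$. Hooley~\cite{hooley} made the following prediction.

\begin{conjecture}[Hooley's conjecture]\label{hooley-conj}
For each fixed $\alpha>0$, one has
$$S(x,\alpha)=\frac{B(\alpha)+o(1)}{\pi^2}\,x^{1/2}\log^2x$$
as $x\to\infty$. Here $B$ is an explicit piecewise polynomial function, equal to $4\alpha^2$ for $\alpha\le 1/2$ and to $4\alpha-1$ for $1/2\le\alpha\le1$.
\end{conjecture}

Once $w$ is chosen, \eqref{pell} asks for $t$ to lie in certain residue classes modulo $w^2$. When $\alpha\le1/2$, the range of $t$ is long enough to cover all classes. When $\alpha>1/2$ it is not, and the problem becomes much harder. The following is known.

\begin{theorem}[Prior results on Hooley's conjecture]\label{prior}\
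\begin{itemize}
\item[(i)] \cite{hooley} Conjecture~\ref{hooley-conj} holds for $0<\alpha\le1/2$.
\item[(ii)] \cite{fouvry} For $1/2\le\alpha\le1$, one has
$$S(x,\alpha)\ge\frac{B(\alpha)-O((\alpha-1/2)^2)-o(1)}{\pi^2}\,x^{1/2}\log^2x.$$
\end{itemize}
\end{theorem}

Fouvry's lower bound (ii) was sharpened for $\alpha$ close to $1/2$ by Bourgain~\cite{bourgain} and by Xi~\cite{xi}. These three works rest on estimates for incomplete exponential sums of Kloosterman type. We know of no published asymptotic formula for any $\alpha>1/2$, either over $\Z$ or over $\F_q[T]$.

In this paper we consider the latter ring, with $q$ fixed. Let $D\in\F_q[T]$ be monic of degree $2n\ge2$. Write $R_D$ for the least degree of $t$ in a solution of~\eqref{pell} with $w\neq0$, and put $R_D=\infty$ if there is no such solution. Then $R_D\ge n$, and $q^{R_D}$ plays the role of $\epsilon_D$. We define
$$F(n,R)\coloneqq\#\{D\text{ monic}:\deg D=2n,\ R_D=R\},\qquad S_q(n,\alpha)\coloneqq\sum_{R\le(1+2\alpha)n}F(n,R),$$
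so that $S_q(n,\alpha)$ corresponds to $S(x,\alpha)$ with $x=q^{2n}$. We also define the constant
\begin{equation}\label{kappa}
\kappa_q\coloneqq\prod_P\left(1+\frac1{(|P|+1)^2}\right)-1,
\end{equation}
where $P$ runs over the monic irreducible polynomials and $|P|=q^{\deg P}$.

Our main theorem evaluates $F(n,R)$ for each $R$ separately.

\begin{theorem}[New results on Hooley's conjecture]\label{main}
There is an absolute constant $C_0$ with the following property. Let $0<\delta<1$, and let $q\ge C_0^{1/\delta}$ be a power of a prime $p\ge5$. Then for all integers $n\ge1$ and $R$ with
\begin{equation}\label{range}
n\le R\le(3-\delta)n,
\end{equation}
one has
$$F(n,R)=\frac{(q-1)^2}{2q}\,q^n\left(\min(R-n,n)+\kappa_q1_{2|R}\max\left(\frac R2-n,0\right)+O_q(1)\right).$$
\end{theorem}

The range of Theorem~\ref{prior}(i) corresponds to $R\le2n$. Taking $\delta=1-\alpha$ and summing over $R$, we obtain the following.

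\begin{corollary}\label{cor}
Let $0<\alpha<1$, and let $q\ge C_0^{1/(1-\alpha)}$ be a power of a prime $p\ge5$. Then
$$S_q(n,\alpha)=\frac{(q-1)^2}{4q}B_q(\alpha)\,q^nn^2+O_q(q^nn),$$
where
$$B_q(\alpha)\coloneqq\begin{cases}4\alpha^2&\text{if }0<\alpha\le1/2,\\ 4\alpha-1+\kappa_q(\alpha-1/2)^2&\text{if }1/2\le\alpha<1.\end{cases}$$
\end{corollary}

\begin{remark}
Since $\kappa_q>0$, the literal analogue of Conjecture~\ref{hooley-conj} is false for $1/2<\alpha<1$, although $B_q(\alpha)\to B(\alpha)$ as $q\to\infty$. The extra term can be explained as follows. If $t_0+w_0\sqrt{D_0}$ is a solution for $D_0$, and $b$ is a non-constant monic divisor of $t_0$, then
$$(t_0+w_0\sqrt{D_0})^2=(2t_0^2-1)+\frac{2t_0w_0}{b}\sqrt{b^2D_0}.$$
This is a solution for $b^2D_0$, and it can be fundamental even though it is a square. The same family exists over $\Z$, but we prove nothing about the integers here.
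\end{remark}

\begin{remark}
We do not obtain an asymptotic formula for $\alpha\ge1$, so that part of the problem remains open. At $\alpha=1$ the cubes of fundamental solutions begin to appear, and the expected number of solutions attached to a single modulus $v$ below can become bounded. For $1\le\alpha\le(p-1)/2$, Propositions~\ref{step-1} and~\ref{step-2} still give $S_q(n,\alpha)\le e^{O(\alpha n)}q^{n+1}$. This matches the predicted exponent of $x$ up to an error of $O(\alpha/\log q)$.
\end{remark}

Most of the work goes into the following estimate. For monic $v$, let $\sigma(v)$ be the largest degree of a polynomial whose square divides $v$. For $c$ coprime to $v$, put
$$\rho_c(a,v)\coloneqq\#\{y\ (v^2):ay^2\equiv c\ (v^2)\}.$$

\begin{theorem}[Square-root cancellation to a square modulus]\label{sqrt}
Let $q$ be a power of a prime $p\ge5$. Let $A\ge0$ and $U\ge V\ge0$ be integers, let $v$ be monic of degree $V$, and let $c$ be coprime to $v$. Then
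\begin{multline*}
\Bigg|\sum_{\deg a=A}\Big(\#\{u\text{ monic}:\deg u=U,\ au^2\equiv c\ (v^2)\}-q^{U-2V}\rho_c(a,v)\Big)\Bigg|\\
\le C^{A+U+1}q^{\frac12\max(A+U-2V,0)+12\sigma(v)+1}
\end{multline*}
for an absolute constant $C$.
\end{theorem}

The expected number of pairs $(a,u)$ is about $q^{A+U+1-2V}$. For large $q$ and small $\sigma(v)$, the error is thus close to the square root of this number. For comparison, detecting the congruence by additive characters and assuming square-root cancellation in each resulting sum over $u$ would only reach $\alpha<2/3$.

\subsection{Overview of proof}

We regard the number of solutions of $au^2\equiv c\ (v^2)$ as a function of $c$. Its behaviour for most $c$ is easy to determine from Weil's bound for character sums. The Pell equation, however, needs the single value $c=1$. We will show that the high degree cohomology of the variety of solutions forms a local system as $c$ varies, and deduce that no value of $c$ is exceptional.

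The argument has five steps.
\begin{itemize}
\item[(i)] Factor $t^2-1$, and so express the number $N(n,R)$ of $D$ having a solution with $\deg t=R$ through the counts $M(U,v)$ of solutions of $au^2\equiv1\ (v^2)$. (This is also how~\cite{hooley} and~\cite{fouvry} begin.)
\item[(ii)] Discard the $v$ with $\sigma(v)$ large, by bounding the dimension of a space of polynomials with many repeated roots.
\item[(iii)] Compactify the variety of solutions, and show that near almost all of its boundary it does not vary with $c$, locally for the \'etale topology.
\item[(iv)] Combine this with a mean square estimate to prove Theorem~\ref{sqrt}, and replace $M(U,v)$ by its expected value $M^\sharp(U,v)$.
\item[(v)] Evaluate the sum of the $M^\sharp(U,v)$, which is a double sum of Jacobi symbols.
\end{itemize}
In the notation of Section~\ref{notation-sec}, these steps give
\begin{equation}\label{chain}
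\begin{split}
N(n,R)&\stackrel{(i)}{=}\asum_{U,V}\sum_{v\in\M_V}M(U,v)
\ \stackrel{(ii)\text{--}(iv)}{\approx}\ \asum_{U,V}\sum_{v\in\M_V}M^\sharp(U,v)\\
&\stackrel{(v)}{\approx}\frac{(q-1)^2}{2q}\,q^n\left(\min(R-n,n)+(1+\kappa_q)1_{2|R}\max\left(\frac R2-n,0\right)\right).
\end{split}
\end{equation}

The use of vanishing cycles to compare a given variety with a generic one goes back to Katz's appendix to~\cite{hooley-katz}. Sawin~\cite{sawin-short}, \cite{sawin-ap} developed this into a method for obtaining square-root cancellation over $\F_q[T]$, for factorization functions in short intervals and in progressions to squarefree moduli. Steps (iii) and (iv) follow his general plan. The new point is the analysis of the boundary for a square modulus in Lemma~\ref{boundary}, where there are two conditions at each simple root of $v$ and the variable $u$ occurs squared. That lemma requires square roots and cube roots of units, which is why we assume $p\ge5$.

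\section{Notation}\label{notation-sec}

\subsection{Asymptotic notation}

From now on $q$ is a power of a prime $p\ge5$. Constants implied by $O(\cdot)$ and $\ll$ are absolute unless a subscript says otherwise. The letter $C$ stands for an absolute constant, which may change from line to line. We write $X\approx Y$ for $X=Y+O_q(q^n)$. We write $1_S$ for the indicator of a statement $S$, and $\E$ for the average over a finite set.

\subsection{Polynomials}

Let $\M_j$ be the set of monic polynomials of degree $j$ in $\F_q[T]$. A sum over $\deg a=A$ runs over all $(q-1)q^A$ polynomials of degree $A$. Other sums over polynomials, including sums over divisors, run over monic ones. We write $|f|=q^{\deg f}$, we write $\mu$ and $\varphi$ for the M\"obius and Euler functions, and $(\frac af)$ is the Jacobi symbol. We abbreviate $\rho_1$ to $\rho$. For any real $s\ge0$ one has
\begin{equation}\label{sigma-tail}
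\#\{v\in\M_V:\sigma(v)\ge s\}\le\sum_{j\ge s}q^jq^{V-2j}\ll q^{V-s}.
\end{equation}

\subsection{Degrees}

Given $R\ge n\ge1$, the symbol $\sum^*_{U,V}$ denotes a sum over the integers $U,V$ with
\begin{equation}\label{uv}
U+V=R-n,\qquad0\le V\le U\le R/2,
\end{equation}
in which a term with $U=V$ has weight $1/2$. For such $U,V$ we set $A\coloneqq R-2U$, so that
\begin{equation}\label{auv}
A+U-V=n.
\end{equation}
For $v\in\M_V$ we then define
\begin{align*}
M(U,v)&\coloneqq\#\{(a,u):\deg a=A,\ u\in\M_U,\ au^2\equiv1\ (v^2)\},\\
M^\sharp(U,v)&\coloneqq q^{U-2V}\sum_{\deg a=A}\rho(a,v).
\end{align*}

\subsection{Sheaves}

We fix a prime $\ell\ne p$ and an isomorphism $\Ql\cong\mathbb C$. A sheaf means a constructible $\Ql$-sheaf. If $\mathcal H$ is a sheaf on a variety $G$ over $\F_q$, and $Q$ is a power of $q$, then $\tr_{\mathcal H,Q}(c)$ is the trace of geometric Frobenius on the stalk of $\mathcal H$ at $c\in G(\F_Q)$.

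\section{Tools}

\subsection{Character sums and point counts}

We need two standard facts about character sums; see~\cite[Chapters 3, 4 and 9]{rosen}. The first follows from Weil's Riemann hypothesis, and the second from quadratic reciprocity.

\begin{lemma}[Character sums]\label{weil}\
\begin{itemize}
\item[(i)] If $\chi$ is a non-principal Dirichlet character modulo $m$, then $|\sum_{f\in\M_j}\chi(f)|\le2^{\deg m}q^{j/2}$.
\item[(ii)] If $a$ is not a constant multiple of a square, then $\sum_{f\in\M_j}(\frac af)=0$ for all $j\ge\deg a$.
\end{itemize}
\end{lemma}

We also need two bounds in terms of the complexity of a system of equations.

\begin{lemma}[Degrees and Betti numbers]\label{complexity}
Let $Y\subset\Aff^m$ be defined over $\Fbar$ by $r\geq 1$ equations of degree at most $d$.
\begin{itemize}
\item[(i)] At most $d^rq^s$ points of $\F_q^m$ lie on irreducible components of $Y$ of dimension at most $s$.
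\item[(ii)] One has $\sum_j\dim H^j_c(Y,\Ql)\le3(d+2)^{m+r}$.
\end{itemize}
\end{lemma}

\begin{proof}
By B\'ezout's inequality, the degrees of the components sum to at most $d^r$. An affine variety of dimension $s$ and degree $d'$ contains at most $d'q^s$ points of $\F_q^m$; see~\cite{lr}. This gives (i). Part (ii) is a case of~\cite[Theorem 12]{katz}.
\end{proof}

\subsection{Consequences of the theory of vanishing cycles}

In this subsection we work over $\Fbar$. Let $E$ and $G$ be smooth varieties, let $X\subset E\times G$ be a locally closed subvariety whose closure is proper over $G$, and let $f\colon X\to G$ be the projection. Fibres over $G$ are indicated by subscripts.

\begin{definition}[Product points]\label{product}
A closed point of $E\times G$ is a \emph{product point} if it has an \'etale neighbourhood $W$ with a morphism $\phi\colon W\to\Aff^r$, for some $r\ge0$, such that
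\begin{itemize}
\item[(a)] the induced morphism $W\to\Aff^r\times G$ is smooth, and
\item[(b)] the preimage of $X$ in $W$ equals $\phi^{-1}(Y)$, as a set, for some locally closed $Y\subset\Aff^r$.
\end{itemize}
The product points are the closed points of an open subset of $E\times G$. We denote its complement by $Z$.
\end{definition}

Taking $Y$ to be empty, we see that $Z$ is contained in the closure of $X$.

\begin{lemma}[Cohomology in high degree is lisse]\label{lisse}
Let $d_1,d_2\geq 0$, and suppose that $\dim X_c\le d_1$ and $\dim Z_c\le d_2$ for every $c\in G(\Fbar)$. Then $R^jf_!\Ql$ is lisse for all $j>d_1+d_2+1$.
\end{lemma}

\begin{proof}
Fibre dimension is a constructible function, so the two bounds hold at all geometric points of $G$. Let $\mathcal F$ be the constant sheaf on $X$, extended by zero to $E\times G$. Its support is proper over $G$. On a neighbourhood $W$ as in Definition~\ref{product}, it is a smooth pullback of a sheaf on $\Aff^r\times G$ that comes from $\Aff^r$. By~\cite[Th.\ finitude, 2.16]{sga}, it follows that $\mathcal F$ is universally locally acyclic over $G$ away from $Z$.

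It is enough to show that all specialization maps of $R^jf_!\Ql$ are isomorphisms. For this we may base change to a strictly henselian trait, with closed point $s$ and geometric generic point $\bar\eta$. Proper base change gives an exact sequence
$$H^{j-1}(E_s,R\Phi\mathcal F)\to H^j_c(X_s,\Ql)\to H^j_c(X_{\bar\eta},\Ql)\to H^j(E_s,R\Phi\mathcal F).$$
The complex $R\Phi\mathcal F$ of vanishing cycles is supported on the proper variety $Z_s$. Nearby cycles are right exact for the perverse $t$-structure (see~\cite[4.4.2]{bbd} or~\cite[\S4]{illusie}), and both fibres of $X$ have dimension at most $d_1$. So the support of $R^i\Phi\mathcal F$ has dimension at most $\min(d_1-i,d_2)$. Since
$$i+2\min(d_1-i,d_2)\le d_1+d_2,$$
the cohomology of $R\Phi\mathcal F$ vanishes in degrees above $d_1+d_2$. Both outer terms of the sequence therefore vanish when $j>d_1+d_2+1$.
\end{proof}

\subsection{Consequences of Deligne's theorem}

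We use two results of Deligne~\cite[3.3.1, 3.4.1]{deligne}. First, if $f$ is a morphism of varieties over $\F_q$ and $\mathcal H$ is mixed of weights at most $w$, then $R^jf_!\mathcal H$ is mixed of weights at most $w+j$. Second, the irreducible constituents of a lisse mixed sheaf are pure. They have the following standard consequence.

\begin{lemma}[Mean squares control lisse sheaves]\label{weights}
Let $G$ be a smooth geometrically connected variety over $\F_q$. Let $\mathcal H_1,\dots,\mathcal H_m$ be mixed sheaves on $G$, each of which is lisse or has weights at most $w$. Fix a choice of signs, and put $\Theta_Q\coloneqq\sum_i\pm\tr_{\mathcal H_i,Q}$. Suppose that
$$Q^{-w}\,\E_{c\in G(\F_Q)}|\Theta_Q(c)|^2$$
stays bounded as $Q\to\infty$ through the powers of $q$. Then for every $c\in G(\F_q)$ one has
$$|\Theta_q(c)|\le q^{w/2}\sum_i\dim(\mathcal H_i)_c.$$
\end{lemma}

\begin{proof}
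Write the signed sum of the lisse $\mathcal H_i$ in the Grothendieck group as $\sum_kn_k[\mathcal F_k]$, where the $\mathcal F_k$ are distinct irreducible lisse sheaves and the integers $n_k$ are non-zero. It suffices to show that every $\mathcal F_k$ has weight at most $w$.

Suppose instead that the largest weight $w'$ exceeds $w$, and let $K$ index the $\mathcal F_k$ of weight $w'$. All other terms contribute $o(Q^{w'/2})$ to $\Theta_Q$, uniformly in $c$. By the hypothesis and purity, we get
$$\sum_{k,l\in K}n_kn_l\,\E_c\tr_{\mathcal F_k\otimes\mathcal F_l^\vee,Q}(c)=Q^{-w'}\,\E_c\Big|\sum_{k\in K}n_k\tr_{\mathcal F_k,Q}(c)\Big|^2=o(1).$$
Let $Q=q^r$. By the trace formula and Deligne's bound, the average on the left equals $\sum_\lambda\lambda^r+o(1)$, where $\lambda$ runs over the eigenvalues of Frobenius on the geometric coinvariants of $\mathcal F_k\otimes\mathcal F_l^\vee$. These eigenvalues have modulus $1$. A tensor product of irreducible representations in characteristic zero is semisimple, so by Schur's lemma the eigenvalue $1$ has multiplicity $1_{k=l}$. Taking Ces\`aro means in $r$, we find that $\sum_{k\in K}n_k^2=0$, which is absurd.
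\end{proof}

\section{First step: reducing to a congruence}

For an integer $R\ge1$, let $N(n,R)$ be the number of $D\in\M_{2n}$ for which~\eqref{pell} has a solution with $\deg t=R$. This vanishes for $R<n$. We also set $N(n,R)=0$ when $R$ is not an integer.

\begin{proposition}[Reduction to a congruence]\label{step-1}
For all $R\ge n\ge1$, one has
$$N(n,R)=\asum_{U,V}\sum_{v\in\M_V}M(U,v).$$
If moreover $R<3n$, then $F(n,R)=N(n,R)-N(n,R/2)$.
\end{proposition}

\begin{proof}
If~\eqref{pell} has a solution with $w\neq0$, then $D$ is not a square. Embed $\sqrt D$ in $\F_q((1/T))$. The solutions $t+w\sqrt D$ form a group, and the degree is a homomorphism from this group to $\Z$. As $2t$ is the sum of a solution and its inverse, a solution of degree $j\ne0$ has $\deg t=|j|$. A solution of degree $0$ has $t$ constant, and hence is $\pm1$. The group is therefore $\pm\epsilon^{\Z}$, where $\epsilon$ has degree $R_D$.

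Thus $D$ is counted by $N(n,R)$ exactly when $R_D$ divides $R$, and in that case there are exactly two values of $t$ of degree $R$. Since $R_D\ge n$, the second claim follows.

The pairs $(D,t)$ correspond bijectively to the pairs $(t,w_0)$ with $\deg t=R$, $w_0\in\M_{R-n}$ and $w_0^2\mid t^2-1$. Indeed, $D$ is the monic associate of $(t^2-1)/w_0^2$, whose leading coefficient is a square. As $t-1$ and $t+1$ are coprime, there is a unique factorization $w_0=uv$ into monic polynomials with
\begin{equation}\label{tuv}
u^2\mid t-1,\qquad v^2\mid t+1.
\end{equation}
So $2N(n,R)$ counts the triples $(t,u,v)$ obeying~\eqref{tuv} with $\deg t=R$ and $\deg uv=R-n$. The symmetry $(t,u,v)\mapsto(-t,v,u)$ lets us restrict to $\deg u\ge\deg v$, with the weights in $\sum^*$. Finally, on writing $t=1-2au^2$, the second condition in~\eqref{tuv} becomes $au^2\equiv1\ (v^2)$.
\end{proof}

\section{Second step: discarding moduli with a large square factor}

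\begin{proposition}[Moduli with a large square factor]\label{step-2}
Let $R\ge n\ge1$, let $U,V$ obey~\eqref{uv}, and let $s\ge0$ be an integer. Then
$$\sum_{v\in\M_V:\,\sigma(v)=s}M(U,v)\le7^{R+1}q^{1+\max(n-s,R/p)}.$$
\end{proposition}

\begin{proof}
Write $v=v_1v_2^2$ with $v_1,v_2$ monic and $\deg v_2=s$. Each triple $(a,u,v)$ that is counted gives a solution of
$$au^2+bv_1^2v_2^4=1$$
with $\deg a\le A$ and $\deg b\le R-2V$, and with $u,v_1,v_2$ monic of prescribed degrees. This is a system of $R+1$ equations of degree at most $7$ in the coefficients. By Lemma~\ref{complexity}(i), it suffices to show that the open subset of solutions over $\Fbar$ with $\deg a=A$ has dimension at most $1+\max(n-s,R/p)$.

On this subset, the map to the polynomial $t=1-2au^2$ of degree $R$ has finite fibres. Let $\gamma_1,\dots,\gamma_r$ be the distinct roots of $t^2-1$, with multiplicities $m_1,\dots,m_r$. A root of $uv$ of multiplicity $k$ has $m_i-1\ge2k-1\ge k+\lfloor k/2\rfloor$. Hence
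\begin{equation}\label{excess}
\sum_i(m_i-1)\ge U+V+s=R-n+s.
\end{equation}
The polynomials $t$ with $t'=0$ form a set of dimension at most $1+R/p$, so we may assume that $t'\ne0$.

Fix the $m_i$ and the signs $e_i=t(\gamma_i)$, and consider the scheme of tuples $(t,\gamma_1,\dots,\gamma_r)$ with distinct $\gamma_i$ and
$$t-e_i=(T-\gamma_i)^{m_i}h_i,\qquad h_i(\gamma_i)\ne0.$$
Let $\omega$ be the number of indices with $p\mid m_i$. For each of them $(T-\gamma_i)^{m_i}$ divides $t'$, so $\omega\le R/p$. Now fix these $\omega$ roots as well. A tangent vector $(\dot t,\dot\gamma_1,\dots,\dot\gamma_r)$ to the resulting fibre satisfies
$$\dot t\equiv-m_i\dot\gamma_i(T-\gamma_i)^{m_i-1}h_i\pmod{(T-\gamma_i)^{m_i}},$$
with $\dot\gamma_i=0$ whenever $p\mid m_i$. Thus $\dot t$ determines the tangent vector, and $\dot t$ is divisible by a fixed polynomial of degree $\omega+\sum_i(m_i-1)$. By~\eqref{excess}, the fibre has dimension at most $\max(n+1-s-\omega,0)$. Adding $\omega$ gives the required bound.
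\end{proof}

\section{Third step: analysing the boundary}\label{sec:boundary}

In this section $A,U\ge0$ and $V\ge1$ are arbitrary integers, and $v\in\M_V$. We write
$$\sigma\coloneqq\sigma(v),\qquad\Delta\coloneqq A+U+1-2V.$$

Let $G$ be the algebraic group over $\F_q$ of units modulo $v^2$. It is an open subset of $\Aff^{2V}$. Let $E$ be the variety of triples $(a,u,z)$, where $a,u$ are non-zero polynomials of degrees at most $A,U$ respectively and $z$ is a scalar, taken modulo the scalings
$$(a,u,z)\mapsto(\lambda a,\lambda'u,\lambda\lambda'^2z).$$
Thus $E$ is the total space of the ample line bundle $\mathcal O(1,2)$ on $\PP^A\times\PP^U$. Define
$$\overline X\coloneqq\{(a,u,z,c)\in E\times G:au^2\equiv zc\ (v^2)\},\qquad X\coloneqq\overline X\cap\{z\ne0\},$$
and let $f\colon X\to G$ be the projection. We do not need $X$ to be dense in $\overline X$.

Since $c\ne0$, the equations determine $z$ linearly. So $\overline X$ embeds as a closed subscheme of $\PP^A\times\PP^U\times G$, and is proper over $G$. On $X$ the equations determine $c$, so $X$ is isomorphic to an open subset of $E$ and has pure dimension $A+U+1$. Each point of $X$ has a unique representative with $u$ monic and $z=1$. Hence, for $c\in G(\F_Q)$, we have
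\begin{equation}\label{points}
\#X_c(\F_Q)=\#\{(a,u)\in\F_Q[T]^2:\deg a\le A,\ u\text{ monic},\ \deg u\le U,\ au^2\equiv c\ (v^2)\}.
\end{equation}
The same normalization splits $X_c$, according to $\deg u$, into $U+1$ affine varieties. Each is defined by $2V$ equations of degree at most $3$. So Lemma~\ref{complexity}(ii) gives
\begin{equation}\label{betti}
\sum_j\dim(R^jf_!\Ql)_c\le3(U+1)5^{A+U+1+2V}.
\end{equation}

We now extend scalars to $\Fbar$, and let $Z$ be as in Definition~\ref{product}.

\begin{lemma}[Product structure at the boundary]\label{boundary}
Let $x=(a,u,0,c)$ be a closed point of $\overline X$. For each root $\gamma$ of $v$, let $i_\gamma$ and $j_\gamma$ be the orders of vanishing of $a$ and $u$ at $\gamma$. Put
$$A'\coloneqq A-\sum_\gamma i_\gamma,\qquad U'\coloneqq U-\sum_\gamma j_\gamma.$$
If $\max(A',U')\ge6\sigma$, then $x$ is a product point.
\end{lemma}

\begin{proof}
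Multiplication of polynomials is \'etale at a tuple of pairwise coprime factors, all but one of which are monic. So on an \'etale neighbourhood $W$ of $x$ we may write
$$a=a_*\prod_\gamma a_\gamma,\qquad u=u_*\prod_\gamma u_\gamma.$$
Here $a_\gamma$ and $u_\gamma$ are monic of degrees $i_\gamma$ and $j_\gamma$, and are powers of $T-\gamma$ at $x$. The factors $a_*$ and $u_*$ have degrees at most $A'$ and $U'$, and are coprime to $v$. Choose $\beta\in\Fbar$ that is not a root of $auv$ at $x$, and use the scalings to arrange that $a_*(\beta)=u_*(\beta)=1$.

We then have \'etale coordinates on $W$ relative to $G$. They consist of $z$, the normalized polynomials $a_*$ and $u_*$, and the non-leading coefficients of the $a_\gamma$ and $u_\gamma$ as polynomials in $T-\gamma$. We call the latter the \emph{root coordinates}. They all vanish at $x$.

Fix a root $\gamma$ of $v$ of multiplicity $k_\gamma$, and write $S=T-\gamma$. The part of the congruence defining $\overline X$ at $\gamma$ is
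\begin{equation}\label{local}
\eta_\gamma a_\gamma u_\gamma^2\equiv z\pmod{S^{2k_\gamma}},\qquad\text{where }\eta_\gamma\coloneqq c^{-1}\frac a{a_\gamma}\left(\frac u{u_\gamma}\right)^2\bmod S^{2k_\gamma}.
\end{equation}
Note that $\eta_\gamma$ is a unit near $x$. We will list functions on $W$ in terms of which, together with $z$, the condition~\eqref{local} has constant coefficients. We shrink $W$, or pass to an \'etale cover, whenever necessary.

If $k_\gamma\ge2$, we list the root coordinates at $\gamma$ and the $2k_\gamma$ coefficients of $\eta_\gamma$.

If $k_\gamma=1$, then $i_\gamma+2j_\gamma\ge2$, because $z=0$ at $x$. There are three cases.
\begin{itemize}
\item Suppose that $i_\gamma\ge2$. We list the root coordinates of $u_\gamma$ and the two coefficients of $\hat a\coloneqq\eta_\gamma a_\gamma\bmod S^2$. Then~\eqref{local} reads $\hat au_\gamma^2\equiv z\ (S^2)$.

\item Suppose that $i_\gamma\le1$ and $j_\gamma\ge2$. As $p\ne2$, we may choose a square root of $\eta_\gamma$ modulo $S^2$. We list the root coordinates of $a_\gamma$ and the two coefficients of $\hat u\coloneqq\eta_\gamma^{1/2}u_\gamma\bmod S^2$. Then~\eqref{local} reads $a_\gamma\hat u^2\equiv z\ (S^2)$.

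\item Suppose that $i_\gamma\le1$ and $j_\gamma=1$. Then $m\coloneqq i_\gamma+2$ is $2$ or $3$, and so is invertible. Write
$$a_\gamma u_\gamma^2=\prod_{l=1}^m(S-r_l)\quad\text{with }r_1=r_2,\qquad\eta_\gamma=\eta_0(1+m\theta S).$$
Choose a unit $\lambda$ on $W$ with $\lambda^m=\eta_0\prod_l(1-\theta r_l)$, and put $\hat r_l\coloneqq\lambda r_l/(1-\theta r_l)$. Then
$$\lambda S-\hat r_l\equiv\frac{\lambda(1+\theta S)(S-r_l)}{1-\theta r_l}\pmod{S^2}.$$
Multiplying over $l$ gives $\prod_l(\lambda S-\hat r_l)\equiv\eta_\gamma a_\gamma u_\gamma^2\ (S^2)$. After rescaling $S$, we see that~\eqref{local} is equivalent to $\prod_l(S-\hat r_l)\equiv z\ (S^2)$, where $\hat r_1=\hat r_2$. We list $\hat r_2,\dots,\hat r_m$.
\end{itemize}

Let $\phi$ consist of $z$ and all the listed functions. Condition (b) of Definition~\ref{product} holds by construction. For (a), we must show that the differentials of these functions relative to $G$ are linearly independent at $x$.

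In each of the three cases, the new functions were obtained from some root coordinates by applying a matrix of functions that is invertible at $x$. Root coordinates vanish at $x$, so the new differentials at $x$ span the same space as the old ones. It is therefore enough to show that, with $z$, $c$ and the root coordinates held fixed, the map
$$(a_*,u_*)\mapsto(\eta_\gamma)_{\gamma:\,k_\gamma\ge2}$$
has surjective differential at $x$. This differential is given by
$$\frac{\dot\eta_\gamma}{\eta_\gamma}\equiv\frac{\dot a_*}{a_*}+2\frac{\dot u_*}{u_*}\pmod{(T-\gamma)^{2k_\gamma}},$$
where $\dot a_*$ and $\dot u_*$ are arbitrary multiples of $T-\beta$ of degrees at most $A'$ and $U'$. Since $k\le3\lfloor k/2\rfloor$ for $k\ge2$, the product of the moduli here has degree at most $6\sigma$. If $A'\ge6\sigma$, then $\dot a_*$ alone covers every residue class modulo this product. If $U'\ge6\sigma$, the same is true of $\dot u_*$.
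\end{proof}

No separate study of the points with $z\ne0$ is needed, because the boundary is ample.

\begin{proposition}[The solution count is governed by lisse sheaves]\label{step-3}
The sheaf $R^jf_!\Ql$ is lisse on $G$ for every $j>j_0$, where
$$j_0\coloneqq\max(\Delta,12\sigma)+12\sigma+1.$$
\end{proposition}

\begin{proof}
Let $c\in G(\Fbar)$. By Lemma~\ref{boundary}, every point of $Z_c$ with $z=0$ has $A',U'<6\sigma$. There are no such points if $\sigma=0$. Otherwise they lie in the images of finitely many varieties $\PP^{A'}\times\PP^{U'}$, of dimension at most $12\sigma-2$.

Now $Z_c$ is a closed subset of $\PP^A\times\PP^U$, on which $z$ is a section of an ample line bundle. So each component of $Z_c$ of positive dimension meets $\{z=0\}$ in a non-empty set of codimension at most $1$. We conclude that $\dim Z_c\le12\sigma$.

Near a product point, $X$ is smooth over some $Y\times G$. At such a point of $X_c$, the local dimension of $X_c$ is therefore $\dim X-\dim G=\Delta$. Hence $\dim X_c\le\max(\Delta,12\sigma)$, and Lemma~\ref{lisse} applies.
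\end{proof}

\section{Fourth step: from most residue classes to all of them}

We keep the notation of Section~\ref{sec:boundary}, and return to working over $\F_q$.

\begin{lemma}[Approximate invariance under squares]\label{invariance}
For all $c,h\in G(\F_q)$, one has
$$|\#X_c(\F_q)-\#X_{ch^2}(\F_q)|\le C^{A+U+V}q^{\frac12\max(A+U-2V,0)+12\sigma+1}.$$
\end{lemma}

\begin{proof}
Fix $h$. For $Q$ a power of $q$ and $c\in G(\F_Q)$, put
$$\Theta_Q(c)\coloneqq\#X_c(\F_Q)-\#X_{ch^2}(\F_Q).$$
By~\eqref{points} and orthogonality,
$$\Theta_Q(c)=\frac1{\#G(\F_Q)}\sum_\chi\overline\chi(c)\big(1-\overline\chi(h)^2\big)\sum_{\deg a\le A}\chi(a)\sum_{\substack{u\text{ monic}\\\deg u\le U}}\chi^2(u),$$
where $\chi$ runs over the Dirichlet characters of $\F_Q[T]$ modulo $v^2$, and $a$ need not be monic. The characters with $\chi^2$ principal contribute nothing. For the others, Lemma~\ref{weil}(i) bounds the two inner sums by $O_{A,V}(Q^{1+A/2})$ and $O_{U,V}(Q^{U/2})$. Since $\#G(\F_Q)\gg_VQ^{2V}$, Parseval's identity gives
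$$\E_{c\in G(\F_Q)}|\Theta_Q(c)|^2\ll_{A,U,V}Q^{A+U+2-2V}=Q^{\Delta+1}\le Q^{j_0}.$$

On the other hand, by the trace formula, $\Theta_Q$ is a signed sum of the trace functions of the sheaves $R^jf_!\Ql$ and of their translates by $h^2$. For $j\le j_0$ these sheaves have weights at most $j_0$, and for $j>j_0$ they are lisse by Proposition~\ref{step-3}. So Lemma~\ref{weights} applies with $w=j_0$. By~\eqref{betti} we obtain
$$|\Theta_q(c)|\le6(U+1)5^{A+U+1+2V}q^{j_0/2}.$$
To finish, note that $j_0\le\max(A+U-2V,0)+24\sigma+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sqrt}]
The left-hand side vanishes if $V=0$, so assume that $V\ge1$. Let $\nu(c)$ be the number of pairs $(a,u)$ with $\deg a=A$, $u\in\M_U$ and $au^2\equiv c\ (v^2)$. This is an alternating sum of the counts~\eqref{points} with the degree bounds $(A,U)$, $(A-1,U)$, $(A,U-1)$ and $(A-1,U-1)$, where a count with a negative bound is zero. By Lemma~\ref{invariance}, the difference $\nu(c)-\nu(ch^2)$ obeys the bound in the theorem for every $h\in G(\F_q)$.

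We now average over $h$. If $u$ is coprime to $v$, then the substitution $y=u/h$ shows that $au^2\equiv ch^2\ (v^2)$ for exactly $\rho_c(a,v)$ values of $h$. Since $U\ge V$, there are exactly $q^{U-2V}\varphi(v^2)$ such $u$ in $\M_U$. Other $u$ do not contribute. Thus
$$\E_{h\in G(\F_q)}\nu(ch^2)=q^{U-2V}\sum_{\deg a=A}\rho_c(a,v),$$
and the theorem follows.
\end{proof}

We can now justify the middle link of~\eqref{chain}.

\begin{proposition}[Replacing $M$ by its expected value]\label{step-4}
Under the hypotheses of Theorem~\ref{main}, with $C_0$ large enough, one has
$$\asum_{U,V}\sum_{v\in\M_V}M(U,v)\approx\asum_{U,V}\sum_{v\in\M_V}M^\sharp(U,v).$$
\end{proposition}

\begin{proof}
Fix $U,V$ obeying~\eqref{uv}, and put $s_0\coloneqq\delta n/52$. By~\eqref{range} and~\eqref{auv},
$$V\le\frac{R-n}2\le\left(1-\frac\delta2\right)n,\qquad A+U-2V=n-V>0.$$
Theorem~\ref{sqrt} with $c=1$ therefore gives
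$$\sum_{v\in\M_V:\,\sigma(v)\le s_0}|M(U,v)-M^\sharp(U,v)|\le C^nq^{V+\frac{n-V}2+12s_0+1}\le C^nq^{n+1-s_0}.$$

Next consider the $v$ with $\sigma(v)>s_0$. Since $R/p\le3n/5\le n-s_0$, Proposition~\ref{step-2} bounds the sum of $M(U,v)$ over these $v$ by $C^nq^{n+1-s_0}$. The sum of $M^\sharp(U,v)$ obeys the same bound, by~\eqref{sigma-tail}, \eqref{auv} and the estimate $\rho(a,v)\le2^V$.

There are $O(n)$ pairs $U,V$, so the total error is $O(nC^nq^{n+1-\delta n/52})$. This is $O_q(q^n)$ as soon as $q^{\delta/52}\ge2C$.
\end{proof}

\section{Fifth step: computing the main term}

For $k\ge0$, define
$$g_k\coloneqq\sum_{b\in\M_k}\frac1{|b|^2}\prod_{P\mid b}\frac{|P|-1}{|P|+1},$$
with $g_k=0$ when $k$ is not an integer. Then $0\le g_k\le q^{-k}$, and by~\eqref{kappa} we have
\begin{equation}\label{gsum}
\sum_{k=0}^\infty g_k=\prod_P\left(1+\frac{|P|-1}{(|P|+1)(|P|^2-1)}\right)=1+\kappa_q.
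\end{equation}

\begin{proposition}[The mean value of $\rho$]\label{step-5}
For all $A,V\ge0$, one has
$$\E_{\deg a=A}\,\E_{v\in\M_V}\,\rho(a,v)=\left(1-\frac1q\right)\left(1+\frac V2g_{A/2}\right)+O\left((A+1)2^Aq^{-A/2}+1_{V=0}\right).$$
\end{proposition}

\begin{proof}
By Hensel's lemma, $\rho(a,v)=1_{(a,v)=1}\prod_{P\mid v}(1+(\frac aP))$. Comparing Euler factors gives
\begin{equation}\label{conv}
\rho(a,v)=\sum_{de=v}\mu^2(e)\left(\frac a{de^2}\right).
\end{equation}
We divide the $a$ into three classes. The first two occur only when $A$ is even.

First let $a=\lambda b^2$, where $b\in\M_{A/2}$ and $\lambda\in\F_q^\times$ is a square. Then
$$\sum_v\rho(a,v)\xi^{\deg v}=\frac{H_b(\xi)}{(1-q\xi)^2},\qquad H_b(\xi)\coloneqq(1-q\xi^2)\prod_{P\mid b}\frac{1-\xi^{\deg P}}{1+\xi^{\deg P}}.$$
On the disc $|\xi|\le2/q$, the function $H_b$ is holomorphic and $|H_b|\le2(7/3)^{A/2}\ll2^A$. By Cauchy's theorem, the coefficient of $\xi^V$ in the series is $q^V(VH_b(1/q)+O(2^A))$. There are $(q-1)/2$ choices of $\lambda$, so this class contributes
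$$\left(1-\frac1q\right)\frac V2g_{A/2}+O(2^Aq^{-A/2})$$
to the average.

Next let $a=\lambda b^2$ with $\lambda$ a non-square. Then $\rho(a,v)\le\rho(\lambda,v)$, and
$$\sum_v\rho(\lambda,v)\xi^{\deg v}=\frac{1-q\xi^2}{1-q^2\xi^2}.$$
The coefficient of $\xi^V$ is at most $q^V$, so this class contributes $O(q^{-A/2})$.

For the remaining $a$, we insert~\eqref{conv}. By Lemma~\ref{weil}(ii), we may restrict to $\deg d<A$. There are then at most $Aq^V$ pairs $(d,e)$, so we may put the first two classes back into this restricted sum at a cost of $O(Aq^{-A/2})$. We are left with
\begin{equation}\label{left}
q^{-V}\sum_{\substack{\deg de=V\\\deg d<A}}\mu^2(e)\,\E_{\deg a=A}\left(\frac ad\right)1_{(a,e)=1}.
\end{equation}

If $d$ is not a square, then M\"obius inversion and Lemma~\ref{weil}(i) bound the inner average by $2^Aq^{-A/2}\sum_{m\mid e}|m|^{-1/2}$. The sum over $m$ has mean $O(1)$ as $e$ runs over the monic polynomials of any given degree. So these $d$ contribute $O(A2^Aq^{-A/2})$ to~\eqref{left}.

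The pairs $(d,e)$ with $d$ a square and $e$ squarefree correspond bijectively, via $v=de$, to the $v\in\M_V$ with $2\sigma(v)<A$. By~\eqref{sigma-tail}, dropping the last condition costs $O(q^{-A/2})$. What remains is
$$\E_{v\in\M_V}\,\E_{\deg a=A}\,1_{(a,v)=1}=\sum_{\deg m\le\min(A,V)}\frac{\mu(m)}{|m|^2}.$$
Since $\sum_m\mu(m)\xi^{\deg m}=1-q\xi$, this equals $1-1/q$ if $A,V\ge1$, and equals $1$ otherwise. Adding the three classes gives the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By~\eqref{auv}, we have
$$\sum_{v\in\M_V}M^\sharp(U,v)=(q-1)q^n\,\E_{\deg a=A}\,\E_{v\in\M_V}\,\rho(a,v).$$
Distinct pairs $U,V$ in~\eqref{uv} have distinct values of $A$ and distinct values of $V$. As $q\ge5$, the error terms of Proposition~\ref{step-5} therefore sum to $O(1)$. Together with Propositions~\ref{step-1} and~\ref{step-4}, this gives
$$N(n,R)\approx\frac{(q-1)^2}q\,q^n\asum_{U,V}\left(1+\frac V2g_{A/2}\right).$$
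Counting the solutions of~\eqref{uv}, we find that
$$\asum_{U,V}1=\frac12\min(R-n,n)+O(1).$$

The terms involving $g_{A/2}$ vanish if $R$ is odd. If $R$ is even, put $k=A/2$. Then $V=R/2-n+k$, and $k$ runs over the integers with $\max(n-R/2,0)\le k\le n/2$. When $R<2n$ we have $V\le k$, so these terms sum to $O(1)$. When $R\ge2n$, we use~\eqref{gsum} and the bound $g_k\le q^{-k}$ to get
$$\asum_{U,V}\frac V2g_{A/2}=\frac{1+\kappa_q}2\left(\frac R2-n\right)+O(1).$$
This establishes the last line of~\eqref{chain}.

It remains to pass to fundamental solutions, using the identity $F(n,R)=N(n,R)-N(n,R/2)$ from Proposition~\ref{step-1}. The second term vanishes unless $R$ is even and $R\ge2n$. In that case $n\le R/2<3n/2$, so~\eqref{chain} applies with $R/2$ in place of $R$ and gives
$$N(n,R/2)\approx\frac{(q-1)^2}{2q}\,q^n\left(\frac R2-n\right).$$
Subtracting this from~\eqref{chain} replaces $1+\kappa_q$ by $\kappa_q$, and the theorem is proved.
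\end{proof}

\end{document}
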